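# Goldberg's density conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a loopless multigraph with maximum degree $\Delta$, density $\Gamma$ and chromatic index $\chi'$. The Goldberg–Seymour theorem gives $\chi'=\Gamma$ when $\Gamma>\Delta$, and otherwise leaves the two values $\Delta$ and $\Delta+1$. Goldberg (1984) conjectured that $\chi'=\Delta$ whenever $\Gamma<\Delta$. For general multigraphs of large degree, this was known only for $\Gamma$ up to about $2\Delta/3$. We prove it for $\Gamma\le(1-\varepsilon)\Delta$ and $\Delta\ge\Delta_0(\varepsilon)$, with no condition on the order or the multiplicities. Thus $\chi'\le\max\{\Delta,(1+o(1))\Gamma\}$ for all multigraphs. The proof combines a system of almost disjoint alternating paths with a local form of Lovász's matching lattice theorem.

***Keywords.*** Chromatic index; graph density; critical multigraph; matching lattice; absorption

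## 1 Introduction

Our graphs are finite and loopless, and parallel edges are allowed. Terms not defined here can be found in [19]. We write $\Delta$ and $\chi'$ for the maximum degree and the chromatic index of a graph $G$, and $E[S]$ for the set of edges with both ends in $S$. A color class contains at most $\lfloor |S|/2\rfloor$ edges of $E[S]$, so $\chi'$ is at least the **density**
$$\Gamma(G)=\max_{S\subseteq V(G),\,|S|\ge2}\left\lceil\frac{|E[S]|}{\lfloor |S|/2\rfloor}\right\rceil .$$

In the 1970s, Goldberg and Seymour conjectured that the lower bounds $\Delta$ and $\Gamma$ nearly determine $\chi'$. Kahn [13] proved this asymptotically. Tashkinov trees and their extensions gave many exact partial results, among them the case $\Delta\le39$ by Chen and Jing [5], and eventually a full proof (see also [4]).

**Theorem 1.1** (Chen, Jing and Zang [6]). *Every graph satisfies $\chi'\le\max\{\Delta+1,\Gamma\}$.*

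It remains to choose between $\Delta$ and $\Delta+1$ when $\Gamma\le\Delta$, which is NP-hard [12]. A second conjecture of Goldberg [11], his *density conjecture*, confines this difficulty to the case $\Gamma=\Delta$.

**Conjecture 1.** *If $\Gamma\le\Delta-1$, then $\chi'=\Delta$.*

Odd multiples of the Petersen graph have $\Gamma=\Delta<\chi'$, so some gap is necessary. Progress on Conjecture 1 has come from bounds on the average degree of critical graphs. Cao and Chen [3] showed that a critical *simple* graph has average degree $(1-o(1))\Delta$, which gives the conjecture asymptotically for simple graphs. For multigraphs, Chen, Ma, Su and Wang verified it for $\Delta\le5$ [7]. They then proved the average degree bound $(2\Delta+2)/3$ [8], which gives $\chi'=\Delta$ when $\Gamma<(2\Delta+2)/3$. Triangles with multiple edges attain their bound, so average degree alone can do no better.

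We prove the conjecture asymptotically for all multigraphs.

**Theorem 1.2.** *For every $\varepsilon>0$ there is $\Delta_0$ such that every graph with $\Delta\ge\Delta_0$ and $\Gamma\le(1-\varepsilon)\Delta$ satisfies $\chi'=\Delta$.*

The Tashkinov tree method needs a missing color at every vertex. Here the nearest vertex of degree less than $\Delta$ may be arbitrarily far away, so errors must be carried to such vertices along long alternating paths. We arrange these paths to be disjoint apart from initial parts of bounded size. This is what makes $\Delta_0$ independent of the order.

Alternating paths in expanding graphs were used for related purposes by Lyons and Nazarov [17] and by Csóka and Lippner [9]. Tutte's condition under expansion was studied by Kastner and Lyons [14]. Our final step follows the absorbing scheme of Kühn and Osthus [15], in which a reserved subgraph can be decomposed together with any sparse regular remainder.

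Section 2 states the main theorem in the form we prove and derives Theorem 1.2. Section 3 constructs the paths, and Section 4 applies them to weighted graphs of bounded degree. Section 5 treats edges of small multiplicity. The proof is completed in Section 6.

## 2 Robust graphs and the main theorem

From now on a graph may have **half-edges**, which have only one end. The word *edge* includes them, and an edge with two ends is *full*. Let $\partial S$ be the set of edges with exactly one end in $S$, including the half-edges at $S$. A perfect matching covers every vertex exactly once and may use half-edges. A path may begin or end with a half-edge.

We identify edge sets with their incidence vectors. The *degree* of a vector $z$ at $v$ is $z(\partial v)$, and $z$ is *balanced* if all its degrees are zero. For a matching $M$ and an $M$-alternating path or cycle $P$, put
$$[P]=(P\setminus M)-(P\cap M).$$

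Every edge carries a direction, and $\partial^-v$ is the set of edges pointing to $v$. Directions serve only as a certificate of expansion, and paths ignore them.

**Definition.** Let $0<\varepsilon<1$. A graph with weights $x\ge0$, all of whose weighted degrees are $1$, is **$\varepsilon$-robust** if $x(\partial^-v)\le(1-\varepsilon)/2$ for every $v$, and $x(\partial S)\ge1+\varepsilon$ for every odd set $S$ with $|S|\ge3$. A $\Delta$-regular graph $G$ is $\varepsilon$-robust if the weighting $G/\Delta$ is.

Since $x(\partial S)=|S|-2x(E[S])$, robustness implies
$$x(\partial S)\ge\varepsilon|S|\quad\text{for every }S.\tag{1}$$

Our main theorem is the following.

**Theorem 2.1.** *For every $\varepsilon$ and all sufficiently large $\Delta$, every $\varepsilon$-robust $\Delta$-regular graph decomposes into perfect matchings.*

**Corollary 2.2.** *For every $\varepsilon$ and all sufficiently large $k$, every graph without half-edges that has $\Delta\le k$ and $\Gamma\le(1-\varepsilon)k$ is $k$-edge-colorable.*

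*Proof.* Every set satisfies $|E[S]|\le\Gamma|S|/2$, so Hall's theorem gives an orientation with in-degrees at most $\lceil\Gamma/2\rceil$. Add outward half-edges to make the graph $k$-regular. An odd set then has $|\partial S|/k\ge1+\varepsilon(|S|-1)$. The graph is $\varepsilon/2$-robust, and Theorem 2.1 applies. ∎

Taking $k=\Delta$ gives Theorem 1.2. It also follows that $\chi'\le\max\{\Delta,(1+o(1))\Gamma\}$ as $\Gamma\to\infty$, and that every graph with $\chi'>\Delta$ has density $(1-o(1))\chi'$.

We use the following standard facts [1, 18]. Their versions with half-edges follow by giving each half-edge a new pendant vertex that need not be covered.

**(S1)** (Edmonds [10].) A vector $x\ge0$ with all degrees $1$ is a convex combination of perfect matchings if $x(\partial S)\ge1$ for every odd $S$.

**(S2)** (Tutte.) A graph without a perfect matching has a **barrier**. This is a connected vertex set $A\cup C_1\cup\dots\cup C_p$ with $p>|A|$, where the $C_i$ are odd components of $G-A$ that carry no half-edges. Every matching misses a vertex of each barrier.

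**(S3)** A regular bipartite graph decomposes into perfect matchings. A vector on a bipartite graph can be rounded so that each entry, each degree, and the sum over one prescribed set of edges at each vertex, goes to its floor or its ceiling.

**(S4)** (Local lemma.) Let each bad event $A$ depend on a set of $|A|$ variables from an independent family. Suppose that, for every variable, the sum of $2^{|A|}\Pr(A)$ over the bad events involving it is at most $1/2$. Then some outcome avoids all bad events.

The next lemma is a form of the Mendelsohn–Dulmage linking principle.

**Lemma 2.3.** *Let $\sigma:V\to\{\pm1\}$ be a bipartition of a graph, and let $d:V\to\mathbb R$. Suppose that $y^+,y^-$ satisfy $\pm\sigma(v)(y^\pm(\partial v)-d(v))\ge0$ for all $v$. Then some vector lying entrywise between $y^+$ and $y^-$ has degrees $d$.*

*Proof.* Attach the free ends of the half-edges to one extra node, and read entries as flows from the positive side to the negative side. The flow $y^+-y^-$ has nonnegative net outflow at every vertex. Hence it is a sum, without cancellation, of cycles and of paths to the extra node. Add suitable fractions of these paths to $y^-$. ∎

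For weighted graphs on the same vertex set, let $\|x-x'\|$ be the largest difference in the weight of a set $\partial^-v$ or in the total weight joining two vertices.

**Lemma 2.4.** *(a) If $x$ is $\varepsilon$-robust, $x'\ge0$ has all degrees $1$, and $\|x-x'\|\le\varepsilon^3/100$, then $x'$ is $\varepsilon/2$-robust.*

*(b) If $x\ge0$ satisfies (1) and its degrees are within $\beta<\varepsilon$ of $1$, then multiplying its entries by suitable factors within $\beta/\varepsilon$ of $1$ makes all degrees $1$.*

*Proof.* (a) The bound on $x'(\partial^-v)$ is clear. By (1), it takes care of odd sets with $|S|\ge4/\varepsilon$. A smaller set loses at most $|S|^2\varepsilon^3/100<\varepsilon/2$ from its boundary.

(b) By Farkas' lemma it suffices to show that $\sum_e x_e|\sum_{v\in e}\pi(v)|\ge\varepsilon\sum_v|\pi(v)|$ for every real function $\pi$. This follows by integrating (1) over the level sets of $|\pi|$. ∎

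In the next lemma $\Delta\to\infty$. Let $\Phi_i$ be bounded functions of independent variables. Assume that each function depends on $O(1)$ variables and each variable affects $O(1)$ functions. A **test** is a sum $\sum t_i\Phi_i$ with $O(\Delta)$ terms and coefficients $0\le t_i=O(1/\Delta)$.

**Lemma 2.5.** *Consider a family of tests in which each $\Phi_i$ occurs $O(\Delta)$ times.*

*(a) In some outcome, every test is within $o(1)$ of its mean.*

*(b) Suppose that each $\Phi_i$ is an indicator depending on at most three variables. Suppose also that bad events are given for which the sums in (S4) are at most $1/4$. Then some outcome avoids these events and makes every test at most $50$ times its mean plus $o(1)$.*

*Proof.* Split the functions into $O(1)$ classes, so that functions in one class use disjoint variables. For (a), Hoeffding's inequality bounds the probability of a deviation $\Delta^{-1/3}$ by $\exp(-\Omega(\Delta^{1/3}))$. Each test shares variables with $O(\Delta^2)$ others, so the symmetric local lemma applies.

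For (b), take a level set $\{i:t_i\ge s\}$ of a test within one class. Let $\mu$ be the sum of its probabilities, and put $k=\lceil50\mu+\sqrt\Delta\rceil$. For each $k$ of its events, declare their simultaneous occurrence bad. This adds at most $(8\mu)^k/k!\le2^{-\sqrt\Delta}$ to any sum in (S4). Each variable is involved in $O(\Delta^2)$ level sets, so (S4) applies. Now integrate over $s$. ∎

## 3 Alternating paths with disjoint tails

Given a matching $M$, a **$v$-path** is an alternating path that starts at $v$ with its $M$-edge and ends with a half-edge. It may consist of a single half-edge of $M$. Switching along it uncovers $v$ and changes no other degree. Edges of weight zero are allowed in what follows.

**Lemma 3.1.** *Let $(G,x)$ be $\varepsilon$-robust, let $M$ be a matching with uncovered set $U$, and put $\kappa=4/\varepsilon$. There is a set $X\supseteq U$ with $M\cap\partial X=\emptyset$ such that:*

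- *each component $X_0$ of $G[X]$ has at most $2|X_0\cap U|/\varepsilon$ vertices;*
- *there are random $v$-paths $Q_v$ in $G-X$, for $v\notin X$, such that $\sum_v\Pr(e\in Q_v)$ is at most $\kappa x_e$ for $e\notin M$ and at most $\kappa$ for $e\in M$.*

In particular, $X=\emptyset$ if $M$ is perfect. Also, each vertex lies on at most $\kappa$ of the paths in expectation.

*Proof.* Call $S$ *closed* if $M\cap\partial S=\emptyset$. Choose a closed $X\supseteq U$ minimizing $x(\partial X)-\varepsilon|X|/2$. Replacing $X_0$ by $X_0\cap U$ and using (1) gives the first assertion.

Let $x'$ be the restriction of $(1-\varepsilon/4)x$ to $G-X$, and put $a(v)=1-x'(\partial v)\ge\varepsilon/4$. For a closed set $S$ disjoint from $X$, comparison of $X$ with $X\cup S$ gives
$$x(\partial_{G-X}S)-x(E(S,X))\ge\varepsilon|S|/2,\qquad\text{and hence}\qquad x'(\partial S)\ge a(S).$$

Add to $G-X$ a new vertex $r$, adjacent to all other vertices and carrying a half-edge. For small $t>0$, use the weights $(1-t)M+tx'$ on $G-X$, the weight $ta(v)$ on $rv$, and the weight on the new half-edge that gives $r$ degree $1$.

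We check (S1). An odd set $S$ avoiding $r$ has boundary weight at least $(1-t)+t(|S|-2x'(E[S]))\ge1$. For even $S$, the boundary weight of $S\cup\{r\}$ is
$$1+(1-t)|M\cap\partial S|+t\,(x'(\partial S)-a(S)).$$
This is at least $1$, by the inequality above if $S$ is closed, and by the smallness of $t$ otherwise.

Take a random perfect matching with these marginals. Condition on its containing $rv$, delete $r$, and let $Q_v$ be the component at $v$ of its symmetric difference with $M$. This is a $v$-path. The conditioning events are disjoint, and each has probability at least $t\varepsilon/4$. An edge $e\notin M$ is present with probability at most $tx_e$, and an edge of $M$ is absent with probability at most $t$. The bounds follow. ∎

We now make the paths disjoint. Fix a graph with a perfect matching $M$ and paths $Q_v$ as above. Let $L$ be large and put $R=L^7$. An alternating path is **long** if it has at least $R+L$ full edges of $M$.

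A **root** $\alpha$ is a random alternating path whose first edge is a fixed edge of $M$, traversed in a fixed direction. This edge may be a half-edge traversed toward its vertex. The path must be long or must end by leaving along a half-edge. Consider a family of roots in which each vertex lies on at most $\kappa'$ paths in expectation. We take $L$ large in terms of $\kappa$ and $\kappa'$, and the implicit constants below depend on these two numbers.

To *trim* a long path, choose $j\in\{1,\dots,R\}$ uniformly and cut the path after its $(j+L-1)$th full $M$-edge. The last $L$ edges of $M$ on the result form its *window*, and the vertices at which it enters them are its *buds*. Trimming leaves other paths unchanged and gives them no buds.

The **bush** grown from a path consists of the trimmed path, called the *stem*, and an independent trimmed copy of $Q_s$ for each bud $s$ of the stem. These copies are the *branches*, and their buds are the *leaves* of the bush.

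Grow independent bushes $B_\alpha$, one from each root, and one from $Q_v$ for each index $(v,i)\in V\times\mathbb Z_2$. If $s$ is a leaf of $B_\alpha$, then $\alpha$ has the *child* $(s,0)$ when $\alpha$ is a root, and the child $(s,i+1)$ when $\alpha=(v,i)$.

A bush has $O(L^8)$ vertices and at most $L^2$ leaves. A given vertex of a path becomes a bud with probability at most $L^{-6}$. Consequently, in expectation,
$$\begin{gathered}\text{a vertex lies in }O(1)\text{ bushes and on }O(L^{-6})\text{ branches,}\\ \text{and an index has }O(L^{-12})\text{ parents.}\end{gathered}\tag{2}$$
By independence, for every $v$,
$$\sum_{\alpha,\beta}\Pr(\beta\text{ is a child of }\alpha\text{ and }v\in B_\beta)=O(L^{-12}).\tag{3}$$

We have three kinds of bad events.

- **(E1)** Two given indices have a given common child.
- **(E2)** For four given distinct indices, $\beta$ is a child of $\alpha$, $\beta'$ is a child of $\alpha'$, and $B_\beta$ meets $B_{\beta'}$.
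- **(E3)** A given window occurs in a given bush, and the $L$ branches or child stems grown from its buds have a common vertex.

**Lemma 3.2.** *For these events the sums in (S4) are at most $1/4$. If none of them occurs, then each root $\alpha$ has an alternating path $P_\alpha$ that begins with its prescribed edge, ends with a half-edge, and lies in the bushes of $\alpha$ and its descendants. The sets $V(P_\alpha)\setminus V(B_\alpha)$ are pairwise disjoint.*

We call $V(B_\alpha)$ the **head** and $V(P_\alpha)\setminus V(B_\alpha)$ the **tail** of $P_\alpha$.

*Proof.* By (2) and (3), the events (E1) and (E2) involving a given bush have total probability $O(L^{-2})$. Paths grown from the buds of a given window are independent. Condition on the first of them and use the inequality of arithmetic and geometric means. They share a vertex with probability at most $O(R)(\kappa/(L-1))^{L-1}$, which is negligible even after multiplication by $(L+1)2^{L+1}$. This proves the first assertion.

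Suppose that no bad event occurs. The descendants of the roots then form disjoint finite trees, and the bushes of descendants of different roots are disjoint.

Fix a root, and let its first edge $m_0$ enter the vertex $z$. (If $m_0$ is a half-edge leaving its vertex, there is nothing to prove.) Take the union of $M$ and all stems and branches in the tree of this root. Delete $m_0$ together with its other end, if it has one. If the resulting graph has a perfect matching, its symmetric difference with $M$ yields $P_\alpha$.

Otherwise it has a barrier $A\cup C_0\cup\dots\cup C_p$. Since $M-m_0$ misses only $z$, we have $p=|A|$ and, say, $z\in C_0$. Moreover $M$ matches $A$ to $C_1,\dots,C_p$ by edges $m_1,\dots,m_p$.

Call a stem or branch *trapped* if it begins by entering some $C_i$ along $m_i$, or if it begins inside $C_i$ and avoids $m_i$. A trapped path can leave a component only by an edge outside $M$, and must then enter some $C_j$ along $m_j$. So it cannot end with a half-edge, and it has a window.

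If the window contains some $m_j$, the path grown from the corresponding bud is trapped. Otherwise the window lies in a single $C_i$. As (E3) does not occur, some path grown from it avoids $m_i$, and that path is trapped. The stem of the root is trapped, so we obtain an infinite descent in a finite tree, a contradiction. ∎

Paths of bounded congestion force barriers to be small.

**Lemma 3.3.** *Let $W$ have maximum degree at most $K$, and let $M$ be a matching of $W$ with uncovered set $U$. Let $T$ be a barrier of $W-Y$, and let $\Sigma\subseteq T$ induce $s$ components. Suppose that all but $t$ vertices $v\in\Sigma$ have a chosen $v$-path in $W$, with no vertex on more than $K$ of these paths. Then*
$$|\Sigma|=O_K(s+t+|Y|+|U\cap T|).$$

*Proof.* Write $T=A\cup C_1\cup\dots\cup C_p$. For each $C_i$ disjoint from $U$, choose an edge $m_i\in M$ from $C_i$ to $A\cup Y$. Let $Y'$ be the set of vertices of $A\cup Y$ not covered by the chosen edges. Then $|Y'|\le|Y|+|U\cap T|$.

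As in the last proof, a path that enters $C_i$ along $m_i$, or starts in $C_i$ and avoids $m_i$, cannot reach a half-edge without meeting $Y'$. Thus the path of a vertex of $A$ meets $Y'$, and $|A\cap\Sigma|\le K|Y'|+t$. It follows that $\Sigma$ meets at most $s+K|A\cap\Sigma|$ of the $C_i$.

Every chosen path meets $Y'$ or uses the edge $m_i$ of one of these components. Each such vertex or edge lies on at most $K$ paths, and the bound follows. ∎

## 4 Two applicable results

The first result approximates a robust weighting, on every edge, by a bounded number of perfect matchings.

**Lemma 4.1.** *For all $\varepsilon,K,\delta$ there is a power of two $N$ with the following property. Every $\varepsilon$-robust $(H,x)$ of maximum degree at most $K$ has $N$ perfect matchings, not necessarily distinct, whose average is within $\delta$ of $x$ on every edge.*

*Proof.* Choose $m,L,b,r,N_0$ in this order, each sufficiently large, with $m$ and $N_0$ powers of two. Take $\lfloor(N_0-1)x_e\rfloor$ copies of each edge, treating half-edges as pendant edges. By (S1), this graph has maximum degree and density at most $N_0-1$. Theorem 1.1 colors it with $N_0$ colors, and each vertex misses at most $K+1$ of them. A *hole* is a vertex together with a color missing there.

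We first arrange that no color has more than four holes in any ball of radius $r$. Divide the balls into boundedly many families of disjoint balls. Given a block of colors and one family, split the block into two halves and pair the colors of one half with those of the other. A Kempe change for such a pair moves at most two holes between the halves.

The Beck–Fiala theorem [2] says that columns of $\ell_1$-norm at most $2$ can be signed so that all row sums have absolute value at most $4$. So we can choose the Kempe changes to make the numbers of holes of the two halves differ by at most four in each ball of the family. Repeat this within the halves, using each family sufficiently often. Later changes do not move holes between blocks, so a bounded number of rounds suffices.

Fix a color class $M$ with uncovered set $U$, and apply Lemma 3.1. Every component $X_0$ of $X$ has at most $r$ vertices. Otherwise each of its holes would have $r$ vertices of $X_0$ within distance $r$, giving $|X_0|\ge r|X_0\cap U|/4$, contrary to that lemma. So $X_0$ has at most four holes and at most $8/\varepsilon$ vertices.

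Apply Lemma 3.2 in $H-X$ with $m$ copies of each $Q_v$ as roots. We obtain $v$-paths $P_v^1,\dots,P_v^m$, whose congestion is bounded in terms of $K,m,L$. Let $W_i$ consist of $M$, all edges at vertices within distance $b$ of $U$, and the paths $P_v^i$ of those of these vertices that lie outside $X$.

We claim that $W_i$ has a perfect matching. Suppose that $T$ is a barrier, containing $h\ge1$ vertices of $U$. If $|T|\le b$, then $T$ is a barrier of $H$, contrary to (S1). Otherwise choose a connected $b$-vertex subset of $T$ around each of the $h$ holes. Their union has at least $bh/4$ vertices, at most $h$ components, and $O(h/\varepsilon)$ vertices in $X$. This contradicts Lemma 3.3 for large $b$.

A perfect matching of $W_i$ agrees with $M$, except on edges within bounded distance of $U$ and on edges meeting a tail of some $P_v^i$. A given edge is of the first kind for a number of colors bounded independently of $N_0$. For each color, it is of the second kind for at most two values of $i$. So the $N=mN_0$ matchings obtained have the required average. ∎

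For the second result, let $(H,x)$ be robust and let $M$ be a perfect matching. Suppose that every vertex $v$ has a $v$-path $P_v$ as in Lemma 3.2, with disjoint tails. Here *bounded* means bounded in terms of the maximum degree and the largest head size. In particular, each vertex lies on boundedly many of the paths.

Let $W_r(Y)$ be the spanning subgraph formed by $M$, the edges at vertices within distance $r$ of $Y$, and the paths $P_v$ of these vertices. For an edge $e$, let $\mathcal C_e$ be the family of alternating cycles of $W_r(e)$ and alternating paths of $W_r(e)$ joining two half-edges. Define the balanced vector
$$k_e=e+\sum_{v\in e}[P_v].$$

**Lemma 4.2.** *There is a bounded $r$ for which the following hold.*

*(a) For all distinct $u,v$, the graph $W_r(\{u,v\})-u-v$ has a perfect matching.*

*(b) The family $\mathcal C_e$ has bounded size, and some member contains $e$ if $e\notin M$. The vector $k_e$ is an integer combination of the vectors $[C]$, $C\in\mathcal C_e$, with bounded coefficients.*

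We need Lovász's matching lattice theorem [16], which concerns connected graphs without half-edges in which every edge lies in a perfect matching. A cut is *tight* if every perfect matching has exactly one edge in it. Both sides of a tight cut are connected. The *lattice* is the set of integer combinations of perfect matchings.

- **(L1)** An integer vector is in the lattice if its restrictions to the two contractions of a tight cut are in their lattices.
- **(L2)** Suppose that the graph is not bipartite, has no nontrivial tight cut, and is not the Petersen graph up to parallel edges. Then every integer vector with all degrees equal is in the lattice.

*Proof of Lemma 4.2.* First, $H-Y$ has a perfect matching whenever $1\le|Y|\le2$. Otherwise take a barrier $T=A\cup C_1\cup\dots\cup C_p$. Each $C_i$ sends weight at least $1$ to $A\cup Y$, so
$$x(\partial(T\cup Y))\le|A|+|Y|-p\le1.$$
By (1), the middle term equals $1$. Then $T\cup Y$ is odd and has at least three vertices, contrary to robustness. In particular, every edge of $H$ lies in a perfect matching.

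Let $W=W_r(Y_0)$, where $Y_0$ is $\{u,v\}$ or $e$. By Lemma 3.3 there is a bounded $b$, independent of $r$, with the following property. If $|Y|\le4$ and a barrier of $W-Y$ contains a vertex $a$ within distance $r-b$ of $Y_0$, then it has at most $b$ vertices. (Otherwise apply that lemma to a connected $b$-vertex subset containing $a$.) Such a barrier is therefore also a barrier of $H-Y$. We draw two consequences.

(i) *If $|Y|\le4$, $Y$ lies within distance $r-b-1$ of $Y_0$, and $H-Y$ has a perfect matching, then so does $W-Y$.* Indeed, $M$ joins every barrier of $W-Y$ to $Y$. This proves (a), and shows that $e$ lies in a perfect matching of $W_r(e)$.

(ii) *Let $a$ be within distance $r-b$ of $Y_0$. Let $F$ be a set of at most two edges of $M_a=M+[P_a]$, at most one of which has an end within distance $b+1$ of $a$. Then $F$ extends to a perfect matching of $W$.* Indeed, a barrier of $W-V(F)$ must contain $a$. It is then a barrier of $H-V(F)$ adjacent to at most one edge of $F$. This is impossible, as every edge of $H$ lies in a perfect matching.

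Now let $W=W_r(e)$. Call an edge *admissible* if it lies in a perfect matching of $W$. By (i) and (ii), $k_e$ is supported on admissible edges. Call a connected set $T$ with $|T|\ge2$ *rigid* if no perfect matching of $W$ has two edges in $\partial T$.

**Claim.** *On the edges meeting a rigid set $T$, the vector $k_e$ agrees with a sum of differences of perfect matchings of $W$.*

Suppose first that $T$ comes within distance $b+2$ of $e$. Let $m$ be the edge of $M$ in $\partial T$, if there is one. Only boundedly many vertices $a$, say at most $b'$, are within distance $b+1$ of $m$ or have $m\in P_a$.

If $|T|>b'$, then $T$ contains some other vertex $a$ within distance $b+b'+2$ of $e$. The path $P_a$ leaves $T$ by an edge $f\notin M$. By (ii), some perfect matching of $W$ contains $f$, and also $m$ if it exists. If $m$ does not exist, then $T$ is even. In both cases this matching has two edges in $\partial T$.

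If $|T|\le b'$, then robustness and (S1) give a perfect matching of $H$ with two edges in $\partial T$. By (i), these two edges extend to a perfect matching of $W$. So for large $r$, no rigid set comes within distance $b+2$ of $e$.

It now follows from (ii) that, for each end $v$ of $e$, the matching $M_v$ has at most one edge in $\partial T$. Take a perfect matching of $W$ containing this edge, if any, and replace its edges inside $T$ by those of $M_v$. The result is a perfect matching that agrees with $M_v$ on all edges meeting $T$. On these edges $k_e=\sum_{v\in e}(M_v-M)$, which proves the claim.

Add a clique $\Omega$ with $|\Omega|=|V|+12$, and replace each half-edge by edges to all vertices of $\Omega$. The perfect matchings of the new graph project onto those of $W$. Delete the edges lying in no perfect matching. The entries of $k_e$ on half-edges have even sum, so $k_e$ lifts to a balanced integer vector, using clique edges to correct the degrees in $\Omega$. Components disjoint from $\Omega$ are rigid, and the claim handles them.

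In the component containing $\Omega$, every nontrivial tight cut has a side disjoint from $\Omega$. To see this, note that the two sides cannot both contain two vertices of $\Omega$. Suppose that a side $T$ contains exactly one, say $\omega$. Permuting $\Omega$, we can make any given perfect matching match $\omega$ inside $\Omega$. So every perfect matching matches $T-\omega$ to itself, contradicting connectedness.

Contract such sides repeatedly. The same argument applies after each contraction. The final graph contains $K_{12}$, so (L2) applies to it. The contracted sets are rigid, so the claim and (L1) show that the lift of $k_e$ is in the lattice. Since it is balanced, its coefficients sum to zero. Hence $k_e$ is an integer combination of differences $M'-M$, and so of vectors $[C]$ with $C\in\mathcal C_e$.

Finally, the tails are disjoint. So every vertex of degree at least three in $W$ is within distance $r+1$ of $e$ or lies in one of boundedly many heads. Also, only boundedly many components of $W$ contain an edge outside $M$. Thus $|\mathcal C_e|$ is bounded. After repeated equations are deleted, the system expressing $k_e$ is one of finitely many integer systems, so it has a bounded solution. ∎

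## 5 Edges of small multiplicity

The constructions above use an edge many times. This section replaces repeated use of edges of small multiplicity by a flexible bipartite graph. Let $G$ be $\varepsilon$-robust and $\Delta$-regular. All other parameters are fixed while $\Delta\to\infty$. Implicit constants depend only on $\varepsilon$, except when we invoke Lemma 2.5, (2) or (3).

### 5.1 A model of bounded degree

Take a large $K$, a number $0<\theta\le1/K$, and an integer $q$. Start from $G/\Delta$ and proceed as follows.

1. Merge edges with the same ends and the same direction, adding their weights. A merged edge is **heavy** if it comprises at least $q$ edges, and **light** otherwise. Discard the light half-edges.
2. By (S3), round the weights of the heavy full edges to multiples of $1/K$, changing their total into and out of each vertex by at most $1/K$. Delete those of weight zero.
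3. Give each vertex two **ports**, one for its incoming and one for its outgoing light edges. While some port has remaining weight less than $\theta$, delete it and hand its remaining edges over to the ports at their other ends. Edges handed over no longer count as remaining.
4. The edges handed to a port form its **bundle**. Discard the bundles of weight less than $1/K$. Replace every other bundle by a **cheap** half-edge with the same weight and direction, at the vertex of that port.
5. Restore all degrees to $1$ by Lemma 2.4(b).

The result $(G^*,x)$ satisfies $\|x-G/\Delta\|=O(1/K)$, so it is $\varepsilon/2$-robust. Its remaining light edges are the **core edges**. Each surviving port $p$ has weight $\ell(p)\ge\theta/2$. Let $\ell(v)$ be the total weight of the core edges at $v$. In $G/\Delta$, each vertex is the far end of bundle edges of total weight less than $2\theta$.

Form $H$ from $G^*$ by replacing the core edges with one half-edge of weight $\ell(p)$ for each surviving port $p$. We call this half-edge a port too. Then $H$ is $\varepsilon/2$-robust and has maximum degree $O(K)$. Ports and cheap half-edges are **virtual**, and the other edges of $H$ are **real**.

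For a core edge $e=pp'$ put $\hat x_e=x_e/(\ell(p)\ell(p'))$. A perfect matching $M$ of $H$ is **$\eta$-typical** if
$$\Big|\sum_{e=pp':\,p'\in M}\hat x_e-1\Big|\le\eta\quad\text{for every port }p.\tag{4}$$

**Lemma 5.1.** *For $\delta,\eta>0$ there is $N$, independent of $q$ and $\Delta$, such that $H$ has $N$ $\eta$-typical perfect matchings whose average is within $\delta$ of $x$ on every edge.*

*Proof.* Apply Lemma 4.1 with accuracy $\min\{\delta,\eta\theta/4\}$. The average of each sum in (4) is then within $\eta/2$ of $1$.

Index the matchings by binary strings. In round $i$, pair the strings that differ only in position $i$. For each pair, exchange the two matchings on each component of their symmetric difference, independently with probability $1/2$. A component contains at most two ports. By Lemma 2.5(a), we can make both new values of every sum in (4) lie within $o(1)$ of the mean of the old values. After $\log_2N$ rounds all the matchings are typical, and their total is unchanged. ∎

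### 5.2 A bipartite network

Let $\tau$ be small in terms of $\varepsilon$. Choose $\gamma\ll\tau$, then $L$ large, and put
$$\rho=L^{-10},\qquad c=\rho\gamma/4.$$
Choose $\eta\ll c$. These numbers depend only on $\varepsilon$ and $\tau$. Let $D$ be any sufficiently large integer, and take $\theta$ small in terms of $K$, $D$ and the numbers just chosen. The integer $q$ is arbitrary.

Let $M$ be $\eta$-typical. Let $M_0$ be its set of real edges, $Z_0$ the set of vertices missed by $M_0$, and $Z\subseteq Z_0$ the set of vertices that $M$ covers by ports.

Fix a small $\theta_1=\theta_1(\varepsilon)$, and form $H'$ by deleting the ports outside $M$ of weight less than $\theta_1$. By Lemma 2.4, $H'$ has an $\varepsilon/4$-robust weighting. By (4), for every port $p'$,
$$\sum_{e=pp':\,p\in H'}\hat x_e\le1+\eta+1/\theta_1=O(1).\tag{5}$$

**Proposition 5.2.** *There are $v$-paths $P_v$ in $H'$ as in Lemma 3.2, a set of **terminals** containing $Z_0$, signs $\sigma(v)=\pm1$, and a family of **threads**, each thick or thin, with the following properties.*

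**(N1)** *The threads are edge-disjoint $M_0$-alternating paths of $G$, along which the signs alternate. Each end of a thread is a terminal or a real half-edge. Its inner vertices are not terminals and lie on no other thread. The thick threads are vertex-disjoint and consist of real edges. Each terminal outside $Z_0$ has its $M_0$-edge on a thick thread. Thin threads meet terminals in edges outside $M_0$.*

**(N2)** *There are weights $y^\pm(T)$, in $[\gamma,\tau]$ for thick $T$ and in $[0,1/D]$ for thin $T$, such that the vectors $z^\pm=M_0+\sum_Ty^\pm(T)[T]$ have degrees at most $3$ and*
$$\pm\sigma(v)\,(z^\pm(\partial v)-1)\ge c\quad\text{at every terminal }v.$$

**(N3)** *At $v\in Z_0$, the thin threads whose edge at $v$ is not in the port or bundle used by $M$ have total weight $O(\tau)$. Any two terminals are joined by $O(1)$ threads.*

**(N4)** *Every virtual half-edge $h$ of $H'$ outside $M$ has a family of **outlets**. These are $M_0$-alternating paths that start at the vertex of $h$ with a light edge, and end in $Z_0$ or with a real half-edge. The outlets of a port are its core edges to ports of $M$. A cheap half-edge has at least $D$ outlets. Their interiors are disjoint from all threads and from the interiors of all other outlets, and only $O(1)$ outlets of cheap half-edges end at any one vertex.*

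**(N5)** *The number of terminals, thread interiors and outlet interiors met by a path $P_v$ is bounded in terms of $L$.*

*The threads can be chosen to avoid any given set of light edges with at most $q$ edges at each vertex.*

*Proof.* **Step 1: a flow.** Put $u_e=\hat x_e$ if both ports of the core edge $e$ are in $M$, and $u_e=0$ otherwise. In $G^*$, attach a dummy half-edge of $x$-weight zero to each vertex of $Z$. Take $M$ without its ports, add $(1-2\eta)u$, and complete all degrees to $1$ with dummy weights, which lie in $[\eta,3\eta]$.

This vector satisfies (S1). If $S\setminus Z$ is odd, an edge of $M$ leaves $S$. If $S\cap Z$ is odd, use the dummies when $|S\cap Z|\ge1/\eta$, and use $u_e=o(1)$ otherwise.

Sample a perfect matching $M^*$ with these marginals, and then the paths $Q_v$ of Lemma 3.1 for $M^*$. Give the distribution of $Q_v$ total mass $\omega(v)$, where $\omega(v)=1$ on $Z$ and $\omega(v)=\ell(v)$ elsewhere. Label the vertices along each path $-,+,-,\dots$.

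Deleting the core and dummy edges breaks a path into *segments*. We ignore pieces with no edge. The segments are $M$-alternating paths of $H'$. Call an end of a segment *marked* unless it is a half-edge. Stop each path at its first long segment, and mark only the first end of that segment.

Let $h(v,s)$ be the mass of the segments with a marked end $v$ labelled $s$. By Lemma 3.1, $h(v,s)=O(\omega(v))$. Switching such a segment raises the degree of $v$ if $v\in Z$, and lowers it otherwise. Define
$$m(v,s)=\begin{cases}\tfrac12-\rho\tau h(v,s),&v\in Z,\\ \rho\tau h(v,s),&v\notin Z.\end{cases}$$

For each core edge $e$ and each ordering $(v,w)$ of its ends, consider the traversals of $e$ with $v$ labelled $+$. Let $g(v,w)$ be the mass of those with $e\notin M^*$, minus the mass of those with $e\in M^*$. Then $-O(u_e)\le g(v,w)\le O(x_e)$. Put
$$f(v,w)=\frac{u_e}{2}+\rho\tau g(v,w)+\frac{\rho\tau}{10}(x_e+u_e),$$
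and let $f^+(v)=\sum_wf(v,w)$ and $f^-(w)=\sum_vf(v,w)$. We have $f\ge u_e/3+\rho\tau x_e/10$, and $f=O(\rho\tau x_e)$ when $u_e=0$.

Switching a path changes only the degree of its first vertex, which is labelled $-$. The mass using a given dummy is $O(\eta)$. Therefore
$$f^+(v)\ge m(v,+)+\frac{\rho\tau\omega(v)}{20},\qquad f^-(v)\le m(v,-)-\frac{\rho\tau\omega(v)}{2}.\tag{6}$$

**Step 2: candidate paths.** Let $\lambda_v$ be the mass of the long segments starting at $v$. Their label at $v$ is $+$ if $v\in Z$, and $-$ otherwise.

Use the construction of Section 3 in $H'$, with the paths that Lemma 3.1 gives for $M$ in $H'$. Take one root for each vertex $v$, which will give $P_v$. If $\lambda_v\ge\gamma^2$, take as a further root a random long segment starting at $v$, preceded by its $M$-port when $v\in Z$. This will give a path $P'_v$. Here $\kappa'=O(\gamma^{-2})$.

We define weighted **slots** as follows.

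- Each labelled segment that is not long is a thick slot. Its weight is its mass, and its head is its vertex set.
- If $\lambda_v\ge\gamma^2$, then $P'_v$ is a thick slot of weight $\lambda_v$, marked at $v$.
- If $\lambda_v<\gamma^2$ and $v\notin Z$, then $P_v$ is a thick slot of weight $\lambda_v$, marked at $v$.
- Every $P_v$ is also a thin slot of weight $\gamma^2$.

The thick slots account for all of $h(v,s)$, except for at most $\gamma^2$ when $v\in Z$.

**Step 3: a random selection.** Give the vertices independent uniform signs. For a thick slot of weight $\lambda$ with $j$ marked ends, toss an independent coin with success probability $2^j\rho\lambda$. The slot is *chosen positively* if the coin succeeds and the signs at its marked ends equal their labels. It is *chosen negatively* if the coin succeeds and these signs are all opposite to the labels. Each event has probability $\rho\lambda$. Choose each thin slot independently with probability $\rho\gamma^2$.

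A chosen slot *fails* if its head meets the head of another chosen slot, or meets the bush of a child of an index other than its own root. The other chosen slots are the **links**, and they are vertex-disjoint. Reset the signs along each link so that they alternate, keeping the signs at marked ends and at the first vertex of a thin link.

Call a vertex *touched* if it lies in the bush of a child, in the head of a chosen slot $P_v$, or on a branch of a chosen slot $P'_v$. The last vertex of a chosen slot $P_v$ or $P'_v$ is touched.

Consider the following three quantities, conditional on the bushes. By the union bound, each is at most a nonnegative combination of indicators depending on at most three nearby bushes. By (2) and (3), a given chosen slot fails with average probability $O(L^8L^{-12}+L^8\rho)\le\gamma^2$. So these combinations have the means shown.

| Quantity | Mean over the bushes |
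|---|---|
| probability that $v$ is touched | $O(\rho\gamma^2)$ |
| expected number of failed slots marked at $v$ | $O(\rho\gamma^2\omega(v))$ |
| probability that the thin slot $P_v$ is chosen and fails | $O(\rho\gamma^4)$ |

Every sum estimated below runs over the light edges at one vertex, with coefficients $O(1/\Delta)$ that do not depend on the bushes. As $H$ has bounded degree, these sums are tests. We first use Lemma 2.5(b) to fix bushes that avoid (E1)–(E3) and for which such sums obey the bounds in the table, up to a constant factor. We then use Lemma 2.5(a) to fix the signs and coins so that the sums below are within $o(1)$ of their conditional means. From now on, expectations are conditional on the bushes.

**Step 4: weights on core edges.** The *core terminals* are the vertices of $Z$, the marked ends of links, and the vertices at which a thick link ends with a port. A vertex of $Z$ is *ordinary* if it is neither touched nor a marked end of a failed slot. Marked ends of links outside $Z$ are also ordinary. All other core terminals are *exceptional*. Ordinary vertices have kept their original signs.

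Remove the ports from $M$ and from the thick links, but keep the cheap half-edges for now. Put $y^+(T)=\tau$ for positively chosen links and $y^+(T)=\gamma$ for negatively chosen links. Let $d(v)$ be $1$ minus the degree of $v$ after these fractional switches. Put $\mu(v)=\rho\gamma$ on $Z$ and $\mu(v)=\gamma/2$ elsewhere.

Define $n(v)=d(v)+\mu(v)$ at positive ordinary vertices and $k(v)=d(v)-\mu(v)$ at negative ordinary vertices. Both functions are zero elsewhere. A chosen slot marked at $v$ either becomes a link or fails, and failure makes a vertex of $Z$ exceptional. Two chosen slots meet at $v$ with probability $O(\rho^2)$. Counting the positively chosen slots and using (6), we get
$$\mathbb E\,n(v)\le m(v,+)+O(\rho\gamma\omega(v))\le f^+(v),$$
$$\mathbb E\,k(w)\ge m(w,-)-O(\rho\gamma\omega(w))-\operatorname{err}(w)\ge f^-(w)-\operatorname{err}(w).$$
Here $\operatorname{err}(w)$ is the second quantity in the table, plus the first if $w\in Z$. Also $\mathbb E\,k(w)=O(f^-(w))$.

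Give a core edge from a positive vertex $v$ to a negative vertex $w$ the weight
$$f(v,w)\,\frac{n(v)}{f^+(v)}\,\frac{k(w)}{f^-(w)}.$$
The total at $w$ is at most $k(w)+o(1)$. The total at $v$ is at least
$$n(v)\Big(1-\sum_w\frac{f(v,w)}{f^+(v)}\,\frac{\operatorname{err}(w)}{f^-(w)}\Big)-o(1).$$

In this sum, $\operatorname{err}(w)/f^-(w)$ counts as $O(\rho\gamma^2)$ for $w\in Z$ and as $O(\gamma^2/\tau)$ otherwise. If $v\in Z$, only an $O(\rho\tau)$ share of $f^+(v)$ goes outside $Z$, so the loss is $O(\rho\gamma^2)$. If $v\notin Z$, then $n(v)\le2\tau$, so the loss is $O(\gamma^2)$. In both cases the loss is much less than $\mu(v)$.

Now let $v$ be a positive exceptional vertex. Let $p$ be its $M$-port if $v\in Z$, and otherwise the port ending its link. Put weight $8\hat x_e$ on each core edge from $p$ to the $M$-port of a negative ordinary vertex. By (4), these values $\hat x_e$ sum to at least $1/3$, so $v$ receives at least $2$. Every exceptional vertex is touched or is a marked end of a failed slot. So by (5), each negative vertex receives only $O(\rho\gamma^2)$ in this way.

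Every positive core terminal now has degree at least $1+2c$, and every negative one has degree at most $1-2c$. Scale down the core weights at positive terminals where necessary, so that all degrees are at most $2$. Each core weight is $o(1)$. At $v\in Z$, the edges outside the $M$-port have $u_e=0$, and so have total weight $O(\rho\tau)$. At an ordinary vertex outside $Z$, the total core weight is $O(\tau)$.

Reversing all signs preserves the distribution in Step 3. The same construction with the signs reversed gives $y^-$, and we include its tests in Step 3 as well.

**Step 5: cheap half-edges.** The terminals are the core terminals and the vertices at which $M$ or a thick link has a cheap half-edge. Such a half-edge has weight at least $\gamma$. At a terminal that is not a core terminal, we change this weight by $\pm2c$ to create the required margins.

By Step 3, each retained bundle has $G/\Delta$-weight at least $\rho\gamma^2/(4K)$ on edges to first vertices of thin links of any given sign. Each vertex receives bundle weight less than $2\theta$. Since $\theta$ is small, Hall's theorem allots to every cheap half-edge $4D+1$ thin links, with no link allotted twice. Each is reached by an edge of the bundle whose ends have opposite signs. Call one of them the *continuation* of the half-edge.

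Each of the other $4D$ links starts a *chain*. Take the bundle edge and follow the link. If it ends with a cheap half-edge outside $M$, replace that half-edge by the edge to its continuation, and go on. No link has two predecessors, so the chains terminate and use disjoint links.

If a chain reaches a virtual half-edge of $M$, drop that half-edge, so that the chain ends in $Z_0$. If it reaches a port outside $M$, replace the port by a core edge to an ordinary vertex of $Z$ of the opposite sign. The weights $3\hat x_e$, together with (5) and (S3), allow these last edges to be chosen with $O(1)$ ending at each vertex.

Replace each cheap half-edge of positive weight by $2D$ of its chains, sharing its weight equally. This changes the degrees at the far ends by $O(1/D)<c$. These chains, and the core edges between core terminals of opposite signs, are the thin threads. The thick threads are the thick links without their virtual half-edges, when any edge is left. Of the other chains of a cheap half-edge, all but $O(1)$ avoid returning to its vertex, and these are its outlets. This gives (N1)–(N4).

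The head of $P_v$ is bounded, its tail meets no link other than $P_v$, and $P_v$ has at most one vertex in $Z_0$. This gives (N5). Finally, the prescribed light edges contribute $o(1)$ to every sum in Steps 4 and 5, so they may be left out. ∎

We give opposite signs to the ends of each $M_0$-edge outside the threads. Then $M_0$ and the threads form a bipartite graph. Every vector on this graph with degree $D$ at all nonterminals has the form $DM_0+\sum_T\beta_T[T]$ on the threads that have inner vertices, and the same expression describes all the vectors used below.

## 6 Proof of Theorem 2.1

We prove the following two statements. In both, $G$ is $\varepsilon$-robust and $\Delta$-regular, and $\Delta$ is sufficiently large.

**A.** *There is $D=D(\varepsilon)$ such that $G$ has a $(D-2)$-regular spanning subgraph $A$ with the following property. For every $2$-regular graph $F$ on $V(G)$, the graph $A+F$ decomposes into perfect matchings.*

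**B.** *For every $\delta>0$, $G$ has a nonempty family of edge-disjoint perfect matchings, of size bounded in terms of $\varepsilon$ and $\delta$, whose average $y$ satisfies $\|y-G/\Delta\|\le\delta$.*

These imply the theorem. Put $\beta=\varepsilon^3/100$, take $D$ from statement A for $\varepsilon/2$, and put $\alpha=\beta/(8D)$ and $s=\lfloor\alpha\Delta\rfloor$. Remove $s$ subgraphs given by A, one after another. This moves the normalized graph by at most $\beta/4$.

Next, remove families given by B, for $\varepsilon/2$ and $\delta=\alpha\beta/4$, until the degree is at most $2s$. A family of size $d$ moves the normalized graph by at most $\delta d/(\alpha\Delta)$, so the total further movement is at most $\beta/4$. By Lemma 2.4(a), the graph stays $\varepsilon/2$-robust throughout both stages, as required.

Put back some of the matchings so that the remaining degree is exactly $2s$. Join two copies of the remainder along their half-edges and apply Petersen's $2$-factor theorem. This splits the remainder into $s$ $2$-regular spanning subgraphs, and each is absorbed by one of the subgraphs from A.

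Statement B is now quick, so we begin with it.

### 6.1 Proof of statement B

Take $\tau$ and $1/K$ small in terms of $\varepsilon$ and $\delta$, and then choose $\eta,D,\theta$ as in Section 5.2. Let $N$ be given by Lemma 5.1 with accuracy $1/K^2$, and put $q=ND$. We obtain typical matchings $M_1,\dots,M_N$ whose average is within $O(1/K)$ of $G/\Delta$.

For each $M_j$ in turn, apply Proposition 5.2, avoiding the light edges used so far. Apply Lemma 2.3 to $Dz^\pm$ with target degree $D$, and round by (S3). At each $v\in Z_0$, the prescribed set of edges is the port or bundle used by $M_j$. This gives a $D$-regular bipartite graph $B_j$ that uses each light edge at most once.

By (N2) and (N3), all but $O(\tau D)$ edges of $B_j$ at any vertex are copies of its $M_j$-edge or belong to the corresponding port or bundle. Hence $\|B_j/D-M_j\|=O(\tau)$. A heavy edge is used at most $ND=q$ times in all. So the $B_j$ are edge-disjoint subgraphs of $G$, and (S3) decomposes them into the required matchings. ∎

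### 6.2 Proof of statement A

Fix $\tau$ and $K$ in terms of $\varepsilon$. Take a typical matching $M$ from Lemma 5.1, apply Proposition 5.2, and apply Lemma 4.2 to $H'$ and the paths $P_v$. In Steps 1 and 2, *bounded* means bounded in terms of $\varepsilon$, independently of $D,\theta,q$. These three parameters are fixed in Step 3.

Let $V_e$ be the union of the sets $V(P_v)$ over all $v$ within distance $r+1$ of $e$. It contains the vertices of every member of $\mathcal C_e$. Each vertex lies in boundedly many sets $V_e$.

**Step 1: an identity in $H'$.** Let $F$ be $2$-regular. For a full edge $f=uv$ of $F$, take the matching given by Lemma 4.2(a). Let $S_f$ consist of the components at $u$ and $v$ of its symmetric difference with $M$. For a half-edge $f$ at $u$, put $S_f=P_u$. The vector
$$\zeta=2\sum_v[P_v]-\sum_{f\in F}[S_f]$$
is balanced and has bounded entries. Being balanced, it equals $\sum_e\zeta_ek_e$.

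For a large bounded integer $t$, define
$$a=2\sum_v[P_v]+t\sum_e\sum_{C\in\mathcal C_e}[C].$$
This vector does not depend on $F$, and all its degrees are $-2$. By Lemma 4.2(b),
$$F+a=\sum_{f\in F}(f+[S_f])+\sum_e\sum_{C\in\mathcal C_e}n_{e,C}[C]\tag{7}$$
with integers $0\le n_{e,C}\le2t$.

Call the summands in (7), counted with multiplicity, **pieces**. A piece contains at most two half-edges of $H'$. Adding vertex-disjoint pieces to $M$ gives a perfect matching of $H'+F$.

**Step 2: attaching outlets.** A virtual half-edge $h\notin M$ lies in exactly $a_h$ pieces. The number $a_h$ is bounded and is at least $t$. The *body* of an outlet is its vertex set without the first vertex. Independently of $F$, we select $a_h$ outlets for each $h$ so that:

- for each $e$, the selected outlets starting in $V_e$ have bodies disjoint from $V_e$ and from each other;
- boundedly many selected outlets end at any vertex.

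To do this, divide the requests for outlets into boundedly many rounds, so that no two requests in one round start in a common $V_e$. By (N4) and (N5), only boundedly many options are excluded for each request. A cheap half-edge has an option left, since $D$ is large. For ports, the weights $2\hat x_e$ give each request total weight at least $1$, and they put load $O(1)$ on each vertex by (5). So (S3) completes the round.

Distribute the selected outlets of $h$ among the pieces containing $h$, serving the pieces $f+[S_f]$ first. The number of these pieces containing $h$ is bounded independently of $t$. So is the number of outlets of $h$ whose bodies meet such a piece or the outlet already given to it. Thus, for large $t$, each of these pieces can be given outlets whose bodies avoid the piece and each other. For the remaining pieces this holds automatically.

*Extend* each piece by dropping its virtual half-edges in $M$ and replacing each other virtual half-edge by $[T]$, where $T$ is the assigned outlet. Make the same changes in $a$, and call the result $g$. Then $g$ does not depend on $F$, and $F+g$ is the sum of the extended pieces. The degree of $g$ at $v$ is $-2+j(v)$, where $j(v)$ is bounded and vanishes outside $Z_0$. Adding vertex-disjoint extended pieces to $M_0$ gives a matching that covers every vertex outside $Z_0$.

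The intersection graph of the extended pieces has bounded chromatic number, say at most $Q_0$. To see this, consider the paths $P_v$ and the bodies of the selected outlets. If two of the paths meet, then one meets the head of the other, and each head is met by boundedly many paths. Each path or body meets boundedly many bodies. So the intersection graph of these sets has an orientation with bounded out-degrees. Each extended piece is covered by boundedly many of these sets, and each set is used for boundedly many pieces. Hence the intersection graph of the pieces has such an orientation too.

**Step 3: the subgraph $A$.** By (N5), an extended piece meets at most $b$ terminals and thread interiors, with $b$ bounded. Choose
$$n\gg b/c,\qquad Q=2^nQ_0,\qquad D'\gg Q/c,\qquad D\gg D'/c,$$
with $D'$ also large compared with all the bounds in Step 2. Then choose $\theta$ as in Section 5.2, and put $q=D$.

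Discard the thin threads that are selected outlets. This changes the degrees of $z^\pm$ negligibly. Regard thin threads as edges, and round $D'y^+$ and $D'y^-$ on them by (S3). We obtain vectors $\tilde z^\pm$ in which every thin thread has weight $0$ or $1/D'$, and which satisfy the inequalities in (N2) with $c/2$ in place of $c$. Call a thin thread **reserved** if it has positive weight in one of these vectors. Each terminal is on at most $7D'$ reserved threads.

Assign a label from $\{1,\dots,n\}$ to each thin thread, to each thick thread together with its terminals, and to each remaining terminal. Choose the labels at random and apply Lemma 2.5(a), with $D'$ in place of $\Delta$. We may then assume that, for each terminal and each label, at most $20D'/n$ reserved threads at that terminal have that label or lead to a terminal with that label.

Remove the reserved threads from $z^\pm$. This changes each degree by at most $7D'/D$. Apply Lemma 2.3 and (S3) to $D$ times the resulting vectors. The target degree is $D$ at nonterminals. At a terminal $v$, it is $D-j(v)$ minus the number of reserved threads at $v$. Finally add $[T]$ for each reserved thread. We obtain a bipartite graph
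$$B=DM_0+\sum_T\beta_T[T]$$
with degrees $D-j(v)$. Here $\beta_T\in\{0,1\}$ for thin threads, $\beta_T=1$ for reserved threads, and $Q\le\beta_T\le D/2$ for thick threads.

Put $A=B+g$. The vector $g$ is bounded and is negative only on $M_0$, so $A\ge0$. The graph $A$ is $(D-2)$-regular. It uses each light edge at most once and each heavy edge at most $q$ times. So it is a subgraph of $G$, and it does not depend on $F$.

**Step 4: decomposing $A+F$.** Divide the extended pieces into $Q$ classes. Within a class, the pieces are vertex-disjoint, and the terminals and thread interiors met by each piece have the same set $J$ of labels, with $|J|\le b$. Let $g_i$ be the sum of class $i$.

For $i=1,\dots,Q$ in turn, we find a sum $s_i$ of vectors $[T]$ such that $M_0+g_i+s_i$ is a perfect matching. We use only thick threads and reserved threads not used before.

Call a terminal *special* if its label is in $J$. From $\tilde z^\pm$, drop the threads with labels in $J$, the thin threads used before, and the thin threads at special terminals that $M_0+g_i$ already covers. The remaining threads avoid all pieces of class $i$. Apart from the covered special terminals, each terminal loses thin weight $O(b/n+Q/D')$.

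An uncovered special terminal lies in $Z_0$, and it may also have lost a thick thread, of weight at most $\tau$. In the vector where its degree must be at least $1$, double the weights of its remaining thin threads. This restores that inequality and adds only $O(b/n)$ at any other terminal.

All these errors together are less than $c/2$. So Lemma 2.3, with target degree $1$, applies to the union of the remaining threads. Rounding by (S3) gives $s_i$.

We have now written
$$A+F=\sum_{i=1}^Q(M_0+g_i+s_i)+\Big(B-QM_0-\sum_{i=1}^Qs_i\Big).$$
The last term has the form $(D-Q)M_0+\sum_T\beta'_T[T]$ with $0\le\beta'_T\le D-Q$, so it is a bipartite graph. It is regular because $A+F$ is regular. By (S3), it decomposes into perfect matchings. This proves statement A, and with it Theorem 2.1. ∎

**Remark.** Conjecture 1 itself remains open, and the proof gives no useful bound on $\Delta_0(\varepsilon)$. The density gap enters in two separate ways. The expansion (1) carries errors to the half-edges in Section 3, while the slack on odd sets excludes tight cuts, and with them the Petersen obstruction, in Lemma 4.2. The congestion in Lemma 3.1 is only linear in $1/\varepsilon$. The large losses come from the sizes of the balls and the lattice coefficients in Section 4, which would be the first things to improve for a gap of order $\Delta^{1-c}$.
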